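\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\ee}{\mathbf e}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\allowdisplaybreaks

\begin{document}

\title[Multi-vortex solutions]{Widely separated multi-vortex solutions for the Ginzburg--Landau equation in $\R^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Ginzburg--Landau equation $-\Delta u=(1-|u|^2)u$ in $\R^2$ has solutions of finite potential energy that are uniformly as close as we wish to a product of radial vortices placed arbitrarily far from one another. Ovchinnikov and Sigal proposed multi-vortex solutions, but the interaction term on which their proposal rested was later shown to vanish. We determine the zeros of our solutions exactly: a central antivortex, and an odd number of concentric regular $k$-gons whose vertices have alternately degree $+1$ and $-1$. Every odd number of polygons occurs. The proof adapts the doubling construction of Duan and Musso for the nonlinear Schr\"odinger equation.
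\end{abstract}

\maketitle

\section{Introduction}

We construct solutions $u:\R^2=\mathbb C\to\mathbb C$ of the problem
\begin{equation}\label{GL}
-\Delta u=(1-|u|^2)u\quad\text{in }\R^2,\qquad \int_{\R^2}(1-|u|^2)^2<\infty .
\end{equation}
These are stationary states of the Gross--Pitaevskii equation $i\psi_t+\Delta\psi+(1-|\psi|^2)\psi=0$, a basic model for superfluids and Bose--Einstein condensates. The associated energy density is $\frac12|\nabla u|^2+\frac14(1-|u|^2)^2$.

Brezis, Merle and Rivi\`ere \cite{BMR} proved that every solution of \eqref{GL} satisfies $|u|\to1$ at infinity and
\begin{equation}\label{quant}
\int_{\R^2}(1-|u|^2)^2=2\pi d^2,
\end{equation}
where $d$ is its degree at infinity. For each integer $d\ne0$ there is a radial vortex $V_d=f_{|d|}(r)e^{id\theta}$. For $d\geq1$ the profile $f_d$ increases from $0$ to $1$, behaves like a positive multiple of $r^d$ at $0$, and satisfies $1-f_d=O(r^{-2})$ at infinity \cite{CEQ,HH}. Mironescu \cite{Mi} proved that every solution of degree $\pm1$ is $V_{\pm1}$, up to a translation and a constant phase. The corresponding question in higher degree, \cite[Open Problem 2.4]{Br}, was recently answered in the negative by Chen, Liu, Wei and Yang \cite{CLWY}. They found a nonradial solution of degree $8$ or $9$ by varying a cone parameter.

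Our subject is a more specific question: \emph{does \eqref{GL} have solutions that are arbitrarily close to a product $\prod_jV_{d_j}(z-\xi_j)$ of several radial vortices, with the centres $\xi_j$ arbitrarily far apart?} Multi-vortex solutions are classical in bounded domains \cite{BBH,PR}, and they exist in the plane for the magnetic equations \cite{TW}. For \eqref{GL} the difficulty is that nothing seems to fix the size of the configuration. To leading order the centres should form a \emph{forceless} configuration, that is, a critical point of $\sum_{j\ne j'}d_jd_{j'}\ln|\xi_j-\xi_{j'}|$. This requires $\sum_{j\neq j'}d_jd_{j'}=0$, and then the function is invariant under dilations.

Ovchinnikov and Sigal \cite{OS} proposed that the next term of the energy, the correlation term, selects the size. Their model configuration is a regular polygon of equal vortices around an antivortex. However, Esposito \cite{Es} showed that this term vanishes for their configurations, and Kurzke \cite{Ku} showed that it vanishes for all forceless configurations. Solutions of this kind do exist for the complex sine-Gordon II equation \cite{CGLYY}, but the authors of that work read their analysis as evidence against such solutions for \eqref{GL}. The theorem of \cite{CLWY} does not provide arbitrarily distant vortices. To our knowledge the question has remained open. We answer it affirmatively.

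The idea comes from the nonlinear Schr\"odinger equation. Wei and Yan \cite{WY} placed $k$ bumps on a large regular polygon, and used $k$ as the perturbation parameter in an equation that has none. Duan and Musso \cite{DM}, in analogy with \cite{MM}, doubled the polygon. Their two copies are at distance of order $\ln k$, where their exponentially small interaction balances a lower order force, and the radius and the gap are found together. We stack $L$ polygons in this way. The balance condition for one polygon asks that a certain function $g$ of the spacing between its vertices be an integer. For $L$ polygons it asks only that $Lg$ be an integer, and this allows the spacing to be arbitrarily large.

Let $L\geq1$ be odd, let $m\geq1$ be an integer, and let $k\equiv m \pmod 2$ be large. Set
\[
d=\frac{k+m}2,\qquad n=\frac{k-m}2 .
\]
Given radii $0<r_1<\dots<r_L$, consider the points
\begin{equation}\label{points}
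\xi_{j,l}=r_j\exp\Big(\frac{i\pi}{k}\big(2l+1+\lfloor j/2\rfloor\big)\Big),\qquad j=1,\dots,L,\quad l=1,\dots,k,
\end{equation}
and the product of radial vortices
\begin{equation}\label{prod}
\Pi(z)=V_{-n}(z)\prod_{j=1}^L\prod_{l=1}^kV_{(-1)^{j-1}}(z-\xi_{j,l}),
\end{equation}
whose degree is $k-n=d$.

Throughout, $v\cdot w=\operatorname{Re}(\bar vw)$, and $w_1,w_2$ denote the real and imaginary parts of a function $w$. The letters $c,C$ denote positive constants independent of $k$.

\subsection{Main results and scheme of the proof}

\begin{theorem}\label{main1}
For every $\delta>0$ there are an odd integer $L\ge1$ and an integer $m\geq1$, with $|m/L-1|<\delta$, such that the following holds. For every large $k\equiv m\pmod2$ there are radii $r_j$ and a solution $u_k$ of \eqref{GL} whose zeros are exactly the origin and the points \eqref{points}, and
\[
\|u_k-\Pi\|_{L^\infty(\R^2)}<\delta,\qquad |\xi_{j,l}|>\frac n\delta,\qquad |\xi_{j,l}-\xi_{j',l'}|>\frac1\delta\quad\text{for }(j,l)\neq(j',l').
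\]
\end{theorem}

The core of $V_{-n}$ has radius about $n$, so all distances are large compared with the cores involved. If we do not insist on a large spacing, the numbers $L$ and $m$ can be prescribed. For $b>0$ define
\begin{equation}\label{lambda}
a=1+b,\qquad \rho=\sqrt{b/a},\qquad \lambda=\lambda(b)=\Big(b+4-\sqrt{b^2+16}\Big)^{1/2}.
\end{equation}

\begin{theorem}\label{main2}
Let $L\geq 1$ be odd and let $m>L$ be an integer. There is $b_*>0$ such that, for every large $k\equiv m\pmod 2$, problem \eqref{GL} has a solution $u_k$ of degree $d$ whose zeros are exactly the origin and the points \eqref{points}. The origin has degree $-n$, each $\xi_{j,l}$ is a nondegenerate zero of degree $(-1)^{j-1}$, and
\begin{equation}\label{radii}
\frac{r_j}{k}\to\frac{\sqrt{1+b_*}}2,\qquad \frac{r_{j+1}-r_j}{\ln k}\to\frac{\sqrt{1+b_*}}{\lambda(b_*)}\qquad\text{as }k\to\infty .
\end{equation}
\end{theorem}

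The case $L=1$ gives a single polygon around an antivortex. Taking $k=2d-m$ and varying $m$, we also see that the number of geometrically distinct solutions of degree $d$ tends to infinity with $d$. Our configurations are not literally those of \cite{OS}: the number of vortices in Theorem \ref{main1} depends on $\delta$, and we claim nothing about the exactly forceless polygon, which is the case $L=m=1$.

We now describe the construction. Call a function $U(x,y)$ \emph{symmetric} if
\[
U(x,y+\pi)=-U(x,y),\qquad U(x,-y)=\overline{U(x,y)},
\]
that is, if $U=\sum_{p\text{ odd}}\hat U_p(x)e^{ipy}$ with real coefficients. All function spaces below consist of symmetric functions. Integrals are over the period cell $\Sigma=\R\times(-\frac\pi2,\frac\pi2)$ unless otherwise indicated. We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the real scalar product and the norm of $L^2(-\frac\pi2,\frac\pi2)$ in the variable $y$. Put
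\[
\ep=\frac2k,\qquad \alpha=\frac{m\ep}2,\qquad z=\frac{\sqrt a}{\ep}\,e^{\ep(x+iy)},\qquad u(z)=e^{i\alpha y}U(x,y).
\]
Since $k\equiv m\pmod 2$, a symmetric $U$ defines a single-valued $u$ on $\mathbb C\setminus\{0\}$, with angular frequencies in $d+k\mathbb Z$. The equation becomes
\[
S(U):=-U_{xx}-(\partial_y+i\alpha)^2U-a_\ep(x)(1-|U|^2)U=0,\qquad a_\ep(x)=ae^{2\ep x}.
\]
The vortices $V_d$ and $V_{-n}$ become exact solutions $F_+(x)e^{iy}$ and $F_-(x)e^{-iy}$. Setting $\ep=0$ and $U=\rho\Psi$ gives the limit equation
\begin{equation}\label{row}
S_0(\Psi):=-\Delta\Psi-\Psi-b(1-|\Psi|^2)\Psi=0 .
\end{equation}
Our building block is a solution of \eqref{row} with one straight row of vortices. Let $\tau(x,y)$ be the distance to $\{0\}\times(\frac\pi2+\pi\mathbb Z)$, and set
\[
\Omega=\frac{\cosh(x+iy)}{|\cosh(x+iy)|},\qquad \Omega_b=f_1(\sqrt a\,\tau)\,\Omega,\qquad \ee(y)=e^{-iy}-\Big(1-\frac{\lambda^2}b\Big)e^{3iy}.
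\]

\begin{proposition}\label{prow}
For each $b>0$, equation \eqref{row} has a smooth symmetric solution $\Psi=\Psi_b$ with $\Psi(-x,y)=\overline{\Psi(x,y)}$. It depends continuously on $b$ in the uniform $C^2$ norm. With $s=1-|\Psi|^2$, the following hold.
\begin{itemize}
\item[(i)] The zero set of $\Psi$ is $\{\tau=0\}$, and the Jacobian of $\Psi$ is positive there.
\item[(ii)] There is a continuous function $\kappa=\kappa(b)\ne0$ such that
\[
\Psi=e^{iy}+\kappa e^{-\lambda x}\ee(y)+O(e^{-4\lambda x/3})\qquad\text{for }x\geq0,
\]
in $C^2$ and locally uniformly in $b$.
\item[(iii)] The form $\mathcal Q(w)=\int|\nabla w|^2-(1+bs)|w|^2+2b(\Psi\cdot w)^2$ is nonnegative on $H^1$. It is coercive on $\{w:\int w\cdot Z=0\}$ whenever $Z\in L^2$ and $\int Z\cdot\Psi_x\ne0$.
\item[(iv)] The function $g(b)=\frac1{2\pi}\int(2s+bs^2)$ is positive and real analytic on $(0,\infty)$, and $g(b)\to\infty$ as $b\to0$.
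\item[(v)] Along some sequence $b\to\infty$ we have $g(b)\to1$ and $\|\Psi_b-\Omega_b\|_\infty\to0$.
\end{itemize}
\end{proposition}

We will obtain the conclusion of Theorem \ref{main2} for every odd $L$, integer $m\geq1$ and $b_*>0$ such that
\begin{equation}\label{H}
g-m/L\quad\text{changes sign at }b_* .\tag{H}
\end{equation}
Assume \eqref{H}. Fix a compact interval $I\subset(0,\infty)$ centred at $b_*$, on which $g-m/L$ has no other zero and $|g-m/L|<m/(4L^2)$. For $1\le j<L$ let $t_j^*=jm/L$ if $j$ is even, and $t_j^*=(L-j)m/L$ if $j$ is odd. Our $L$ parameters range over
\begin{equation}\label{box}
(b,t)\in\mathbb S:=I\times\prod_{j=1}^{L-1}\big[\tfrac12t_j^*,2t_j^*\big],
\end{equation}
and all estimates as $k\to\infty$ will be uniform on $\mathbb S$. We put $t_0=t_L=0$. The positions $x_j$ of the rows are defined by
\begin{equation}\label{gaps}
x_1=0,\qquad x_{j+1}=x_j+h_j,\qquad 2\lambda^2\kappa^2\|\ee\|^2e^{-\lambda h_j}=\pi\ep t_j .
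\end{equation}
Thus $h_j=\lambda^{-1}\ln k+O(1)$. Let $\Lambda=(\ln\ep)^2$, so that $x_L=o(\Lambda)$, and set
\[
\bar x_0=-\Lambda/2,\qquad \bar x_j=(x_j+x_{j+1})/2\quad(1\le j<L),\qquad \bar x_L=\Lambda/2 .
\]

The involution $Jw(x,y)=-iw(x,y+\frac\pi2)$ multiplies $e^{ipy}$ by $i^{p-1}$. It preserves symmetry and equation \eqref{row}. Define
\begin{equation}\label{rows}
\Psi^{(j)}(x,y)=(J^{\lfloor j/2\rfloor}\Psi)\big((-1)^{j-1}(x-x_j),y\big),\qquad
P_j=\begin{cases}e^{iy},&j\text{ odd},\\(-1)^{j/2}e^{-iy},&j\text{ even}.\end{cases}
\end{equation}
Then $\Psi^{(j)}$ tends to $P_{j-1}$ as $x\to-\infty$ and to $P_j$ as $x\to+\infty$. Let $\chi(x)\in[0,1]$ be a smooth cutoff with uniformly bounded derivatives, equal to $1$ for $|x|\le\Lambda-1$ and to $0$ for $|x|\geq\Lambda$. The approximate solution is
\[
U_0=\chi\rho\Phi+(1-\chi)F_\pm e^{\pm iy}\quad\text{for }\pm x\geq0,\qquad\text{where}\quad \Phi=\sum_{j=1}^L\Psi^{(j)}-\sum_{j=1}^{L-1}P_j .
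\]
Finally, fix an even function $0\le\eta\in C_c^\infty(-1,1)$ with $\eta(0)=1$, let $Z_j=\eta(x-x_j)\partial_x\Psi^{(j)}$, and set
\begin{gather*}
X=\Big\{\phi\in H^1:\ \int e^{2\ep x}(e^{iy}\cdot\phi)^2<\infty\Big\},\\
\mathbb E=\Big\{\phi\in X:\ \int\phi\cdot Z_j=0,\ j=1,\dots,L\Big\},
\end{gather*}
with the natural Hilbert norm. We first solve $S(U_0+\phi)=\sum_jc_jZ_j$ with $\phi\in\mathbb E$. We then choose $(b,t)$ so that all $c_j$ vanish.

Several of our tools are borrowed. The reduced equations come from a local Pohozaev identity, as in \cite{PWY}, and they are of the kind met for clustered layers \cite{MNW}. The row $\Psi$ is a wall between two plane waves, like the domain boundaries of \cite{MNT}. We find it as a minimizing heteroclinic in a function space, in the spirit of \cite{ABG}. Its nondegeneracy rests on ground state substitutions, as does that of $V_1$ in \cite{dFK}.

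\medskip
\noindent\textbf{Plan of the paper.}
Section \ref{s2} carries out the reduction and proves both theorems. Section \ref{s3} contains the estimates for $F_\pm$ and $U_0$, and the proof of Proposition \ref{prow}. Section \ref{s4} computes the reduced equations.

\section{Proof of Theorems \ref{main1} and \ref{main2}}\label{s2}

We start with the expansion that governs the choice of parameters. It is proved in Section \ref{s4}.

\begin{proposition}\label{pexp}
Let $U$ be smooth and symmetric, with $\|U-U_0\|_{C^1(\{|x|\le\Lambda\})}\le C\ep^{3/5}$. For $j=1,\dots,L$,
\[
\mathcal F_j:=\frac1{\pi\ep\rho^2}\int_{\bar x_0}^{\bar x_j}\la S(U),U_x\ra\,dx=
\begin{cases}t_j-jg(b)+o(1),&j\text{ even},\\ m-jg(b)-t_j+o(1),&j\text{ odd}.\end{cases}
\]
\end{proposition}

Let $\mathbf L=S'(U_0)$. Its quadratic form is
\[
\mathbf Q(\phi)=\int|\phi_x|^2+|(\partial_y+i\alpha)\phi|^2-a_\ep(1-|U_0|^2)|\phi|^2+2a_\ep(U_0\cdot\phi)^2 .
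\]
We bound it from below with a loss near the central vortex. Let $\gamma(x)=1$ for $x\geq-3\Lambda$ and $\gamma(x)=\ep$ for $x<-3\Lambda$.

\begin{lemma}\label{lcoer}
There is $c_0\in(0,1)$ such that, for large $k$,
\begin{equation}\label{coer}
\mathbf Q(\phi)\geq c_0\int\gamma^2\big(|\nabla\phi|^2+|\phi|^2\big),\qquad\phi\in\mathbb E .
\end{equation}
\end{lemma}

\begin{proof}
We use Lemmas \ref{lF}, \ref{lA} and \ref{lU}, and the notation $q_\pm$, $\nu_\pm$, $A_b$ introduced there. Choose functions $\chi_0,\dots,\chi_{L+1}$ of $x$ with $\sum\chi_j^2=1$ and $\sup\sum|\chi_j'|^2=o(1)$. The transition from $\chi_0$ to $\chi_1$ takes place in $[-2\Lambda,-\Lambda]$, that from $\chi_j$ to $\chi_{j+1}$ in the middle third of $[x_j,x_{j+1}]$ for $1\le j<L$, and that from $\chi_L$ to $\chi_{L+1}$ in $[\Lambda,2\Lambda]$. We have
\[
\mathbf Q(\phi)=\sum_j\mathbf Q(\chi_j\phi)-\int\sum_j|\chi_j'|^2|\phi|^2,
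\]
and $\gamma=1$ wherever some $\chi_j'\ne0$. So it suffices to prove \eqref{coer} for each $w=\chi_j\phi$.

Let $1\le j\le L$. On the support of $w$ we have $U_0=\rho\Psi^{(j)}+o(1)$ and $a_\ep=a+o(1)$, and $\int w\cdot Z_j=0$. Since $a(1-\rho^2|\Psi|^2)=1+bs$ and $a\rho^2=b$, Proposition \ref{prow}(iii) gives $\mathbf Q(w)\geq c\|w\|_{H^1}^2$. The constant is uniform for $b\in I$ by continuity.

Let $j=L+1$. On the support of $w$ we have $U_0=F_+e^{iy}$, $q_+=1+o(1)$ and $a_\ep F_+^2=a_\ep-q_+\geq b-o(1)$. For each $x$, the $y$-integral of the last three terms of $\mathbf Q$ is therefore at least
\begin{equation}\label{slice}
\la A_bw,w\ra-o(1)\big(\|w_y\|^2+\|w\|^2\big)\geq c\big(\|w_y\|^2+\|w\|^2\big).
\end{equation}

Let $j=0$, and write $F=F_-$, $\nu=\nu_-$. By \eqref{Feq} and an integration by parts,
\[
D:=\int|w_x|^2+(\nu^2-q_-)|w|^2=\int F^2|\partial_x(w/F)|^2 .
\]
Moreover,
\[
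\mathbf Q(w)=D+\int|(\partial_y+i\alpha)w|^2-\nu^2|w|^2+2a_\ep F^2(e^{-iy}\cdot w)^2 .
\]
The $y$-integral in the last term is nonnegative for every $x$, because $|p+\alpha|\geq1-\alpha=\nu$ for odd $p$. For $-3\Lambda\le x\le-\Lambda$ it is bounded below as in \eqref{slice}, with $\bar w$ in place of $w$. As $F'/F$ is bounded, $\mathbf Q(w)$ controls the squared $H^1$ norm of $w$ on $\{x\geq-3\Lambda\}$.

It remains to show that $D\geq c\ep^2\|w\|_{H^1}^2$. Define $x_*$ by $a_\ep(x_*)=\frac12$, so that $|x_*|\le C/\ep$. Since $F$ increases and $w=0$ for $x\geq-\Lambda$,
\[
|w(x,y)|\le\int_x^0F\,|\partial_x(w/F)|\,dx'\qquad(x<0).
\]
Hence $\int_{\{x>x_*\}}|w|^2\le C\ep^{-2}D$. Now $\nu^2-q_-\geq\frac14$ for $x\le x_*$, and $\nu^2-q_-\geq-1$ everywhere. The first expression for $D$ thus gives $\int|w_x|^2+|w|^2\le C\ep^{-2}D$. For the derivative in $y$ we only need a bound by $\mathbf Q(w)\geq D$, and $\int|w_y|^2\le C\mathbf Q(w)+C\int|w|^2$ provides it. Altogether $\mathbf Q(w)\geq c\ep^2\|w\|^2_{H^1}$, which is what \eqref{coer} requires.
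\end{proof}

An exponential weight will absorb both this loss and the growth of $a_\ep$. Let $\beta=\sqrt{c_0}/2$ and
\[
\omega(x)=\begin{cases}e^{\beta(|x|-\Lambda)_+},&x\geq-2\Lambda,\\ e^{\beta\Lambda},&x\le-2\Lambda,\end{cases}
\]
and define
\[
\|\phi\|_*^2=\int\gamma^2\omega^2\big(|\nabla\phi|^2+|\phi|^2\big),\qquad \|f\|_{**}^2=\int\gamma^{-2}\omega^2|f|^2 .
\]

\begin{lemma}\label{lerr}
We have $\|S(U_0)\|_{**}\le C\ep^{2/3}\Lambda^{1/2}$.
\end{lemma}

\begin{proof}
The error vanishes for $|x|\geq\Lambda$. For $|x|\le\Lambda$, Lemma \ref{lU} gives $S(U_0)=\rho S_0(\Phi)+O(\ep^{2/3})$, and $S_0(\Phi)=O(\ep)$ outside $[x_1,x_L]$. On $[x_j,x_{j+1}]$ put $v=\Psi^{(j)}-P_j$ and $w=\Psi^{(j+1)}-P_j$. The functions $P_j$, $P_j+v$ and $P_j+w$ solve \eqref{row}. Hence
\[
|S_0(P_j+v+w)|\le C|v||w|\le Ce^{-\lambda h_j}\le C\ep,
\]
and $S_0(\Phi)=O(\ep)$ there too.
\end{proof}

\begin{proposition}\label{pred}
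For large $k$ and all $(b,t)\in\mathbb S$ there are a smooth $\phi\in\mathbb E$ and real numbers $c_j$ such that $S(U_0+\phi)=\sum_jc_jZ_j$. The map $(b,t)\mapsto\phi\in C^1_{\rm loc}$ is continuous, and so are the $c_j$. Moreover,
\begin{gather}
\|\phi\|_{C^1(\{|x|\le3\Lambda\})}\le C\ep^{3/5},\label{ph1}\\
|\phi|\le\ep^2\ \text{ for }x\le-2\Lambda,\qquad |\phi|\le C\ep^{3/5}e^{-\beta(x-\Lambda)/2}\ \text{ for }x\geq2\Lambda.\label{ph2}
\end{gather}
\end{proposition}

\begin{proof}
The coefficient $a_\ep(1-|U_0|^2)$ is bounded, by Lemma \ref{lF}. So for fixed $k$ the form $\mathbf Q$ is bounded on $X$, and by Lemma \ref{lcoer} it is coercive on $\mathbb E$. If $\|f\|_{**}<\infty$, the Lax--Milgram theorem gives a unique $\phi=Tf\in\mathbb E$ with $\mathbf L\phi-f\in\operatorname{span}\{Z_j\}$.

Let $\omega_M=\min(\omega,M)$ with $M\geq1$. This weight equals $1$ on the supports of the $Z_j$, so $\omega_M\phi$ and $\omega_M^2\phi$ lie in $\mathbb E$. Testing with $\omega_M^2\phi$ gives
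\[
\mathbf Q(\omega_M\phi)=\int\omega_M^2f\cdot\phi+\int|\omega_M'|^2|\phi|^2 .
\]
Since $|\omega_M'|\le\beta\gamma\omega_M$, the last term is absorbed by \eqref{coer}. Letting $M\to\infty$, we obtain $\|Tf\|_*\le C\|f\|_{**}$.

Write $S(U_0+\phi)=S(U_0)+\mathbf L\phi+N(\phi)$, where
\[
N(\phi)=a_\ep\big(2(U_0\cdot\phi)\phi+|\phi|^2(U_0+\phi)\big).
\]
The number $e^{\beta\Lambda}$ exceeds every fixed power of $1/\ep$, and $2\ep<\beta/2$ for large $k$. Hence $\gamma\omega\geq1$ and $a_\ep\gamma^{-1}\omega\le C(\gamma\omega)^2$. The Sobolev inequality on each side of $\{x=-3\Lambda\}$ bounds the $L^4$ and $L^6$ norms of $\gamma\omega\phi$ by $C\|\phi\|_*$. Therefore, in the unit ball of $\|\cdot\|_*$,
\[
\|N(\phi)-N(\tilde\phi)\|_{**}\le C\big(\|\phi\|_*+\|\tilde\phi\|_*\big)\|\phi-\tilde\phi\|_* .
\]
By Lemma \ref{lerr}, the map $\phi\mapsto-T(S(U_0)+N(\phi))$ is a contraction of $\{\|\phi\|_*\le\ep^{3/5}\}$. Its fixed point is the required solution.

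Testing the equation with $Z_j$ gives $c_j=O(\ep^{3/5})$. Interior elliptic estimates then give smoothness and \eqref{ph1}. For $|x|\geq2\Lambda$ the interior $H^2$ estimate gives
\[
|\phi(x,y)|\le C(1+a_\ep(x))\|\phi\|_{H^1(\Sigma\cap\{|x'-x|<1\})},
\]
and \eqref{ph2} follows.

Finally, fix $k$ and let the parameters converge. The solutions stay bounded in $X$ and in $C^2_{\rm loc}$. Any subsequential limit lies in the same ball and solves the limiting problem, so it is the unique fixed point. This proves continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
If $m>L$, Proposition \ref{prow}(iv) and (v) show that the analytic function $g-m/L$ takes both signs. So \eqref{H} holds for some $b_*$. From now on we use only \eqref{H}.

\emph{Step 1: choice of the parameters.} Let $U=U_0+\phi$ be given by Proposition \ref{pred}. The quantities $\mathcal F_j$ of Proposition \ref{pexp} are continuous on $\mathbb S$. For $j<L$ we have $|jg(b)-jm/L|<t_j^*/4$, so $\mathcal F_j$ has opposite signs on the faces $t_j=t_j^*/2$ and $t_j=2t_j^*$. Since $L$ is odd and $t_L=0$,
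\[
\mathcal F_L=m-Lg(b)+o(1),
\]
which has opposite signs on the two faces $b\in\partial I$. By the Poincar\'e--Miranda theorem, all $\mathcal F_j$ vanish at some point of $\mathbb S$. At this point $c_j\int Z_j\cdot U_x=0$ for each $j$, while
\[
\int Z_j\cdot U_x=\rho\int\eta|\Psi_x|^2+o(1)>0 .
\]
Thus $S(U)=0$. The equation $\mathcal F_L=0$ also shows that $b\to b_*$ as $k\to\infty$.

The function $u=e^{i\alpha y}U$ is bounded and solves the Ginzburg--Landau equation away from the origin, so it extends to a smooth entire solution. By \eqref{ph2}, $u-V_d=O(|z|^{-\beta/(2\ep)})$ at infinity. Hence $u$ solves \eqref{GL} and has degree $d$.

\emph{Step 2: the zeros in $x\geq-3\Lambda$.} There are none in $x\geq3\Lambda$, by \eqref{ph2} and Lemma \ref{lF}. The lines $x=\bar x_1,\dots,\bar x_{L-1}$ cut the $(x,y)$-plane into $L$ cells. In the part of the $j$th cell where $|x|\le3\Lambda$, we have $U=\rho\Psi^{(j)}+o(1)$ in $C^1$. By Proposition \ref{prow}(i) and (ii), $U$ has there exactly one zero near each zero of $\Psi^{(j)}$, and no others. These zeros are nondegenerate, of degree $(-1)^{j-1}$.

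The zero set of $U$ is invariant under reflection in every line $y\in\frac\pi2\mathbb Z$. By local uniqueness, the zeros are therefore the points with $y\in\frac\pi2(1+\lfloor j/2\rfloor)+\pi\mathbb Z$ and $x=\hat x_j$, for some $\hat x_j=x_j+o(1)$. They correspond to \eqref{points} with $r_j=\ep^{-1}\sqrt a\,e^{\ep\hat x_j}$. Now \eqref{radii} follows from \eqref{gaps}.

\emph{Step 3: the zeros in $x\le-3\Lambda$.} Write $F=F_-$, $\nu=\nu_-$ and $\sigma(x)=\|\phi(x,\cdot)\|^2/F(x)^2$. Every angular frequency of the smooth function $u$ has modulus at least $n$, so $u=O(|z|^n)$ at the origin. Hence $M=\sup_{x\le-2\Lambda}\sigma$ is finite, and $F^2\sigma'\to0$ as $x\to-\infty$. For $x\le-2\Lambda$, the function $v=\phi/F$ satisfies
\[
(F^2v_x)_x=F^2\big(-(\partial_y+i\alpha)^2-\nu^2\big)v+a_\ep F\,(|U|^2-F^2)U .
\]
The operator in parentheses is nonnegative. Also, by \eqref{ph2},
\[
(|U|^2-F^2)\,U\cdot\phi=(2U\cdot\phi-|\phi|^2)\,U\cdot\phi\geq-\tfrac18|\phi|^4\geq-\tfrac18\ep^4|\phi|^2 .
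\]
Taking the scalar product with $v$, we find $(F^2\sigma')'\geq-\ep^4Ma_\ep F^2$. Since $F$ increases, one integration gives $\sigma'\geq-\ep^3Ma_\ep$. A second gives $M\le\sigma(-2\Lambda)+C\ep^2M$. Thus $M\le C\ep^4$.

In this region $\phi$ solves a homogeneous linear elliptic system with bounded coefficients, and $0\le F'\le F$. Interior estimates yield $|\phi|\le C\ep^2F$ for $x\le-3\Lambda$. In other words, $|u-V_{-n}|\le C\ep^2|V_{-n}|$ in the corresponding disc. So the origin is the only zero in that disc, and its degree is $-n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $\delta'>0$ be small. By Proposition \ref{prow}(v) and continuity, there is an open interval on which
\[
b>1/\delta',\qquad |g(b)-1|<\delta',\qquad \|\Psi_b-\Omega_b\|_\infty<\delta' .
\]
By Proposition \ref{prow}(iv), $g$ is analytic and not constant on $(0,\infty)$. So it is strictly monotone on a subinterval. Fractions with odd denominator are dense, so this subinterval contains a point $b_*$ satisfying \eqref{H} for some $m\geq1$ and some odd $L$. Let $u=u_k$ be the solutions constructed above. By \eqref{radii}, the sides of the polygons tend to $\pi\sqrt{1+b_*}$, the distances between different polygons tend to infinity, and $r_j/n\to\sqrt{1+b_*}$. This gives the required separation if $\delta'$ is small.

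It remains to compare $u$ with $\Pi$. We replace $x_j$ by $\hat x_j$ in \eqref{rows}, at the cost of an error $o(1)$, and define $\Omega^{(j)}$ and $\Omega_b^{(j)}$ by the same formula. Lemma \ref{lF} gives $F_+-F_-=o(1)$ for $x\geq0$. With Lemma \ref{lU}, \eqref{ph1} and \eqref{ph2}, it follows that on the whole $j$th cell
\begin{equation}\label{cmp1}
U=F_-\Psi^{(j)}+o(1).
\end{equation}

The phase of $\prod_l(z-\xi_{j,l})=z^k-\xi_{j,1}^k$ is $e^{iy}(J^{\lfloor j/2\rfloor}\Omega)(x-\hat x_j,y)$, and that of $V_{-n}$ is $e^{i(\alpha-1)y}$. Hence
\[
e^{-i\alpha y}\frac{\Pi}{|\Pi|}=\prod_{j=1}^L\big[(J^{\lfloor j/2\rfloor}\Omega)(x-\hat x_j,y)\big]^{(-1)^{j-1}} .
\]
In the $j$th cell, the $j$th factor is $\pm\Omega^{(j)}$ and the product of the others is $\pm1+o(1)$. The overall sign is $+$ in the last cell, as one sees by letting $x\to\infty$. It is then $+$ in every cell, because $\Omega^{(j)}$ and $\Omega^{(j+1)}$ both equal $P_j+o(1)$ on $x=\bar x_j$.

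For the modulus we use $1-f_1(r)\le Cr^{-2}$. Given $z$ and one of the polygons, the $N$th nearest vertex is at distance at least $cN\sqrt a$ from $z$ when $N\geq2$. Here $c$ is an absolute constant, since any $N$ vertices include two at distance at least $2cN\sqrt a$. Let $z$ be in the $j$th cell. The nearest vertex of the $j$th polygon contributes the factor $|\Omega_b^{(j)}|+o(1)$ to $|\Pi|$. Its other vertices together contribute $1+O(1/a)$. The distance from $z$ to the other $L-1$ polygons tends to infinity, so by dominated convergence they contribute $1+o(1)$. Thus
\begin{equation}\label{cmp2}
e^{-i\alpha y}\Pi=F_-\Omega_b^{(j)}+O(1/a)+o(1),
\end{equation}
with an absolute constant in $O(1/a)$. By \eqref{cmp1} and \eqref{cmp2}, $\limsup_k\|u_k-\Pi\|_\infty\le C\delta'$ with $C$ absolute. Choosing $\delta'$ small completes the proof.
\end{proof}

\begin{remark}
For the degrees in \eqref{prod}, the sum $\sum_{j\ne j'}d_jd_{j'}$ of the introduction equals $d^2-n^2-kL=k(m-L)$. Point vortices would therefore require $m=L$, at any scale. The true condition is $m=Lg(b)$, and the dependence of $g$ on $b$ selects the scale. Analyticity spares us the computation of $g-1$, which is why the vanishing of the correlation term does no harm. The rotations in \eqref{points} are chosen to make all $t_j^*$ in \eqref{box} positive: polygons $j$ and $j+1$ are staggered for odd $j$ and aligned for even $j$.
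\end{remark}

\section{Auxiliary estimates and lemmas}\label{s3}

We begin with the radial vortices. With $\nu_\pm=1\pm\alpha$ and $q_\pm=a_\ep(1-F_\pm^2)$, their equation reads
\begin{equation}\label{Feq}
F_\pm''=(\nu_\pm^2-q_\pm)F_\pm .
\end{equation}

\begin{lemma}\label{lF}
On $\R$ we have $0\le F_\pm'\le\nu_\pm F_\pm$ and $0\le q_\pm\le1+C\ep^{2/3}$. For $x\geq-4\Lambda$ we have $|q_\pm-1|\le C\ep^{2/3}$. For $|x|\le4\Lambda$ we have $F_\pm=\rho+O(\ep^{2/3})$ in $C^2$.
\end{lemma}

\begin{proof}
Drop the index. The function $e^{\nu x}(F'-\nu F)$ decreases and vanishes at $-\infty$, so $F'\le\nu F$. Since $F$ increases, $e^{-2\ep x}q$ decreases. Let $T=\ep^{-1/3}$. As $F>0$, Sturm's comparison theorem gives $\min_{[x-T,x]}q\le\nu^2+\pi^2T^{-2}$. Hence
\[
q(x)\le e^{2\ep T}(\nu^2+\pi^2T^{-2})\le1+C\ep^{2/3}.
\]
In particular $F^2=1-q/a_\ep\geq\rho^2/2$ for $x\geq-4\Lambda$. For such $x$ put $\mu=\nu^2-e^{2\ep T}q(x)$. If $\mu>0$, then $F''\geq\mu F(x)$ on $[x,x+T]$, so $1\geq F(x+T)\geq\frac12\mu T^2F(x)$. Thus $\mu\le C\ep^{2/3}$, which is the lower bound for $q$. For $|x|\le4\Lambda$ it follows that $F-\rho$ and $F''$ are $O(\ep^{2/3})$. By interpolation, so is $F'$.
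\end{proof}

Next we study the plane wave $e^{iy}$. For symmetric functions of $y$ alone, let
\begin{gather*}
G_b(\psi)=\tfrac12\big(\|\psi_y\|^2-\|\psi\|^2\big)+\tfrac b4\big\|1-|\psi|^2\big\|^2,\\
A_bw=-w_{yy}-w+2b(e^{iy}\cdot w)e^{iy}.
\end{gather*}
Both terms of $G_b$ are nonnegative, since only odd frequencies occur. For small $w$,
\begin{equation}\label{taylor}
G_b(e^{iy}+w)=\tfrac12\la A_bw,w\ra+O(\|w\|_\infty^3).
\end{equation}

\begin{lemma}\label{lA}
The lowest eigenvalue of $A_b$ is $\lambda^2>0$. It is simple, with eigenfunction $\ee$, and all other eigenvalues exceed $2\lambda^2$. On $[0,\frac\pi2]$,
\begin{equation}\label{esign}
\ee_1\geq\frac{\lambda^2}b\cos y,\qquad \ee_2\le-\frac{\lambda^2}b\sin y .
\end{equation}
If $\psi_1,\psi_2\geq0$ on $[0,\frac\pi2]$, then, locally uniformly in $b$,
\begin{equation}\label{key}
G_b(\psi)\geq c\|\psi-e^{iy}\|_{H^1}^2 .
\end{equation}
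\end{lemma}

\begin{proof}
The $p$th Fourier coefficient of $A_bw$ is $(p^2-1)\hat w_p+b(\hat w_p+\hat w_{2-p})$. The mode $p=1$ has eigenvalue $2b$. The pair $\{-1,3\}$ gives the matrix $\left(\begin{smallmatrix}b&b\\b&b+8\end{smallmatrix}\right)$, with eigenvalues $b+4\pm\sqrt{b^2+16}$ and lower eigenvector $\ee$. The other pairs have eigenvalues at least $8$. Since $0<\lambda^2<\min(b,4)$, the spectral assertions follow. With $\vartheta=1-\lambda^2/b\in(0,1)$,
\[
\ee_1=(1+3\vartheta-4\vartheta\cos^2y)\cos y,\qquad \ee_2=-(1+3\vartheta-4\vartheta\sin^2y)\sin y,
\]
which gives \eqref{esign}.

Inequality \eqref{key} holds near $e^{iy}$ by \eqref{taylor}. It holds for large $\psi$ because $G_b(\psi)\geq\frac12\|\psi\|_{H^1}^2-C$. A bounded sequence with $G_b\to0$ has a subsequence converging strongly in $H^1$ to a zero of $G_b$. The zeros are $\pm\cos y\pm i\sin y$, and only $e^{iy}$ has the prescribed signs. This proves \eqref{key}. The constant is locally uniform because $G_b$ increases with $b$.
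\end{proof}

\begin{proof}[Proof of Proposition \ref{prow}]
Call a symmetric $w$ \emph{even} if $w(-x,y)=\overline{w(x,y)}$, and \emph{odd} if $w(-x,y)=-\overline{w(x,y)}$. Let $K=(0,\infty)\times(0,\frac\pi2)$. Even functions in $H^1_{\rm loc}$ correspond, by reflection, to pairs $(w_1,w_2)$ on $K$ with $w_1=0$ on $\{y=\frac\pi2\}$ and $w_2=0$ on $\{y=0\}\cup\{x=0\}$.

\emph{Step 1: existence, uniqueness and (i).} Let $E(b)$ be the infimum, over even $\Psi\in H^1_{\rm loc}$, of
\[
\mathcal E_b(\Psi)=\int_\R\Big(\tfrac12\|\Psi_x\|^2+G_b(\Psi(x,\cdot))\Big)dx .
\]
It is finite. Replacing $\Psi_1,\Psi_2$ by their absolute values on $K$ does not change the energy. So we may take a minimizing sequence with $\Psi_1,\Psi_2\geq0$ on $K$. By \eqref{key}, $\Psi-e^{iy}$ is bounded in $H^1(K)$ along it. Lower semicontinuity on bounded $x$-intervals gives a minimizer $\Psi$ with the same signs and with $\Psi-e^{iy}\in H^1(K)$. It is a smooth solution of \eqref{row}, and $\Psi-e^{iy}\to0$ with all derivatives as $x\to\infty$. Since $\Psi_2(0,\cdot)=0$, we have $E(b)>0$. The function $W=\rho\Psi$ solves $-\Delta W=a(1-|W|^2)W$, so $|W|\le1$ by the maximum principle.

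Both components of $\Psi$ solve $-\Delta v=qv$, with $q=1+bs$. By the strong maximum principle,
\[
\Psi_1>0\ \text{ in }D_1=\R\times(-\tfrac\pi2,\tfrac\pi2),\qquad \Psi_2>0\ \text{ in }D_2=(0,\infty)\times(0,\pi).
\]
This identifies the zeros. At $(0,\frac\pi2)$ we have $\partial_x\Psi_1=\partial_y\Psi_2=0$, and Hopf's lemma gives $\partial_y\Psi_1<0<\partial_x\Psi_2$. This proves (i).

For $j=1,2$ and real $v\in H^1_0(D_j)$,
\[
\int_{D_j}|\nabla v|^2-qv^2\geq\int_{D_j}\Psi_j^2|\nabla(v/\Psi_j)|^2 .
\]
Indeed, equality holds for test functions, and Fatou's lemma gives the general case. As $\Psi_j\notin L^2(D_j)$, we conclude that
\begin{equation}\label{even}
\int|\nabla w|^2-q|w|^2>0\qquad\text{for all even }w\in H^1\setminus\{0\}.
\end{equation}
For such $w$, equation \eqref{row} gives
\[
\mathcal E_b(\Psi+w)-\mathcal E_b(\Psi)=\frac12\int\big(|\nabla w|^2-q|w|^2\big)+\frac b4\int\big(|\Psi+w|^2-|\Psi|^2\big)^2>0 .
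\]
So the minimizer with these signs is unique, and we call it $\Psi_b$.

If $b'\to b$, then $\Psi_{b'}$ is a minimizing family for $\mathcal E_b$. By uniqueness it converges to $\Psi_b$ in $C^2_{\rm loc}$. The total energies converge, so the energy in $\{|x|>T\}$ is uniformly small for large $T$. By \eqref{key}, $\Psi_{b'}-\Psi_b\to0$ in $H^1$. The equation then gives convergence in $H^2$ and in the uniform $C^2$ norm.

\emph{Step 2: the expansion in (ii).} The function $w=\Psi-e^{iy}$ tends to $0$ as $x\to\infty$, locally uniformly in $b$, and $w_{xx}=A_bw+O(|w|^2)$. Hence $\|w\|''\geq(\frac34\lambda)^2\|w\|$ for large $x$, in the sense of distributions. By comparison and elliptic estimates, $w$ and its derivatives are $O(e^{-3\lambda x/4})$. So the quadratic term is $O(e^{-3\lambda x/2})$.

The component of $w$ along $\ee$ is therefore $(\kappa e^{-\lambda x}+O(e^{-3\lambda x/2}))\ee$ for some $\kappa$. The orthogonal component satisfies $\|w^\perp\|''\geq2\lambda^2\|w^\perp\|-Ce^{-3\lambda x/2}$, so $\|w^\perp\|=O(e^{-4\lambda x/3})$. Elliptic estimates give the expansion in $C^2$. The constants are locally uniform in $b$, so $\kappa$ is a locally uniform limit of continuous functions of $b$. We show that $\kappa\neq0$ in Step 4.

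\emph{Step 3: proof of (iii).} Let $\mathcal L$ be the operator of $\mathcal Q$, and let $\mathcal Q_K$ be the same form integrated over $K$. The odd function $\zeta=-\Psi_x\in H^1$ solves $\mathcal L\zeta=0$, that is,
\begin{equation}\label{zeta}
(-\Delta-q+2b\Psi_j^2)\zeta_j=-2b\Psi_1\Psi_2\,\zeta_{3-j},\qquad j=1,2 .
\end{equation}
On $K$ put $w_1=\min(\zeta_1,0)$ and $w_2=\max(\zeta_2,0)$. Both vanish on $\{x=0\}$, and $w$ extends to an even function. We test \eqref{zeta} with $w$ on $K$. The boundary terms on the horizontal sides vanish by symmetry, and we get
\[
0=\mathcal Q_K(w)+2b\int_K\Psi_1\Psi_2\big[(\zeta_1-w_1)w_2+(\zeta_2-w_2)w_1\big]\geq\mathcal Q_K(w).
\]
By \eqref{even}, $w=0$. Thus $\zeta_1\geq0\geq\zeta_2$ in $K$. If one component of $\zeta$ vanished identically, so would the other by \eqref{zeta}, which is impossible. The strong maximum principle now gives
\[
\zeta_1>0\ \text{ in }(0,\infty)\times(-\tfrac\pi2,\tfrac\pi2),\qquad \zeta_2<0\ \text{ in }\R\times(0,\pi).
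\]
The components of any odd $w\in H^1$ belong to $H_0^1$ of these two domains. Write $w_j=\zeta_j\sigma_j$. Using \eqref{zeta} for test functions and then Fatou's lemma, we obtain
\[
\mathcal Q_K(w)\geq\int_K\zeta_1^2|\nabla\sigma_1|^2+\zeta_2^2|\nabla\sigma_2|^2+2b\Psi_1\Psi_2|\zeta_1\zeta_2|(\sigma_1-\sigma_2)^2 .
\]
Even and odd functions are $\mathcal Q$-orthogonal. Together with \eqref{even}, this shows that $\mathcal Q\geq0$ and $\ker\mathcal L=\R\Psi_x$. As $x\to\pm\infty$, $\mathcal L$ tends to $-\partial_x^2+A_b$ or to its complex conjugate. Its essential spectrum therefore lies in $[\lambda^2,\infty)$. So $0$ is a simple isolated eigenvalue, and (iii) follows.

\emph{Step 4: $\kappa\neq0$.} By Step 3 and \eqref{esign}, $v(x)=\la\zeta,\ee\ra$ is positive for $x>0$. We have $\zeta_{xx}=A_b\zeta+M\zeta$, where the self-adjoint matrix $M(x,y)$ tends to $0$ in $C^1$ as $x\to\infty$. The function $M\ee$ is symmetric, so $|(M\ee)_1|\le o(1)\cos y$ and $|(M\ee)_2|\le o(1)\sin y$ on $[0,\frac\pi2]$. By \eqref{esign}, $|\la\zeta,M\ee\ra|\le o(1)v$.

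With $\mu=\frac76\lambda$ it follows that $v''\le\mu^2v$ for large $x$. Then $e^{-\mu x}(v'+\mu v)$ is nonincreasing and tends to $0$, so $e^{\mu x}v$ is eventually nondecreasing. This is incompatible with $v=O(e^{-4\lambda x/3})$. Hence $\kappa\ne0$.

\emph{Step 5: proof of (iv).} By \eqref{even} and Step 3, $\mathcal L:H^2\to L^2$ is invertible on even functions. Equation \eqref{row} is polynomial in $(b,\Psi_1,\Psi_2)$. The analytic implicit function theorem and the continuity from Step 1 show that $b\mapsto\Psi_b-\Psi_{b_0}\in H^2$ is analytic, for any fixed $b_0$. So $E$ is analytic, and $E'=\frac14\int s^2$. Multiplying \eqref{row} by $\Psi$ gives $E=\frac b2\int s-\frac b4\int s^2$. Therefore
\begin{equation}\label{gE}
g(b)=\frac2\pi\Big(\frac{E(b)}b+(1+b)E'(b)\Big),
\end{equation}
which is positive and analytic. For $b\le1$ we have $bG_1\le G_b$. Using $\Psi_b(x/\sqrt b,y)$ as a competitor for $\mathcal E_1$, we get $E(1)\le E(b)/\sqrt b$. Thus $g(b)\geq\frac2\pi E(1)b^{-1/2}$ for $b\le1$.

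\emph{Step 6: proof of (v).} We have $|\nabla\Omega|=|\tanh(x+iy)|=\tau^{-1}+O(\tau)$ for small $\tau$, and $\Omega-e^{\pm iy}=O(e^{-2|x|})$ in $C^1$ as $x\to\pm\infty$. The competitor $\min(1,\sqrt b\,\tau)\Omega$ gives $E(b)\le\frac\pi2\ln b+C$ for large $b$. Hence there is a sequence $b\to\infty$ along which
\begin{equation}\label{pot}
b\int s^2=4bE'(b)\le2\pi+o(1).
\end{equation}
Identify $(x,y)$ with $x+iy$. The functions $z\mapsto W(\frac{i\pi}2+z/\sqrt a)$ solve the Ginzburg--Landau equation and have uniformly bounded derivatives. A subsequence converges in $C^1_{\rm loc}$ to a solution $u$ with $u(0)=0$ and $\int_{\R^2}(1-|u|^2)^2\le2\pi$. By \eqref{quant}, equality holds and the degree is $\pm1$. By Mironescu's theorem and the signs of $\Psi_1,\Psi_2$, we have $u=iV_1$. In particular $b\int s^2\to2\pi$, and $g(b)\to1$ by \eqref{gE}.

The limit $iV_1$ exhausts the bound \eqref{pot}. Since the rescaled functions are uniformly Lipschitz, $|\Psi|\to1$ along every sequence of points with $\sqrt a\,\tau\to\infty$.

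Suppose now that $|\Psi_b-\Omega_b|\geq c$ at points $\pi_b\in\overline K$, along a subsequence. The convergence to $iV_1$ forces $\sqrt a\,\tau(\pi_b)\to\infty$. The phases $\varphi$ of $\Psi$ and $\varphi_0$ of $\Omega$ take values in $[0,\frac\pi2]$ on $K$, and they agree on $\partial K\setminus\{\frac{i\pi}2\}$. They extend boundedly across this set by reflection, and they satisfy
\[
\operatorname{div}(|\Psi|^2\nabla\varphi)=0,\qquad \Delta\varphi_0=0 .
\]
Translate $\pi_b$ to the origin and rescale by $\min(\tau(\pi_b),1)$. Along a subsequence, $K$ converges to a quadrant, a half-strip or a strip. Away from the image of $\frac{i\pi}2$, which is at distance at least $1$ from the origin, $|\Psi|\to1$ locally uniformly. By the Caccioppoli and De Giorgi estimates, $\varphi-\varphi_0$ converges there locally uniformly, up to the boundary, along a further subsequence. The limit is bounded and harmonic, and it vanishes on the boundary except at one point at most. So it is zero. This contradicts the choice of $\pi_b$ and proves (v).
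\end{proof}

\begin{lemma}\label{lU}
The following estimates hold in $C^2$:
\begin{gather*}
\Phi=\Psi^{(j)}+\Psi^{(j+1)}-P_j+O(\ep)\quad\text{for }x_j\le x\le x_{j+1},\\
\Phi=\Psi^{(1)}+O(\ep)\quad\text{for }x\le x_1,\qquad \Phi=\Psi^{(L)}+O(\ep)\quad\text{for }x\geq x_L,\\
U_0=\rho\Phi+O(\ep^{2/3})\quad\text{for }|x|\le3\Lambda .
\end{gather*}
\end{lemma}

\begin{proof}
Each omitted row is at distance at least $\min_jh_j$. By Proposition \ref{prow}(ii) and \eqref{gaps}, it differs from its limit by $O(\ep)$. For $\pm x\geq\Lambda-1$ we have $\Phi=e^{\pm iy}+O(\ep)$, so the last estimate follows from Lemma \ref{lF}.
\end{proof}

\section{Proof of Proposition \ref{pexp}}\label{s4}

Define
\begin{gather*}
Y(x)=\int_{-\pi/2}^{\pi/2}\big((1-|U|^2)^2-a^{-2}\big)\,dy,\\
H(x)=\tfrac12\|(\partial_y+i\alpha)U\|^2-\tfrac12\|U_x\|^2+\tfrac14a_\ep Y-\tfrac\pi2\rho^2 .
\end{gather*}
Differentiating, and integrating by parts in $y$, we find $H'=\la S(U),U_x\ra+\frac\ep2a_\ep Y$. Hence
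\begin{equation}\label{poh}
\pi\ep\rho^2\mathcal F_j=H(\bar x_j)-H(\bar x_0)-\frac\ep2\int_{\bar x_0}^{\bar x_j}a_\ep Y\,dx .
\end{equation}
Write $U=\rho\psi$. Since $1-|U|^2=a^{-1}\big(1+b(1-|\psi|^2)\big)$, we have
\begin{equation}\label{Y}
aY=\rho^2\int_{-\pi/2}^{\pi/2}\big(2(1-|\psi|^2)+b(1-|\psi|^2)^2\big)\,dy,
\end{equation}
and consequently
\begin{equation}\label{Hpsi}
H=\rho^2\Big(G_b(\psi)-\tfrac12\|\psi_x\|^2+\alpha\la i\psi,\psi_y\ra\Big)+\frac{\alpha^2}2\|U\|^2+\frac{a_\ep-a}4\,Y .
\end{equation}

We first compute the integral in \eqref{poh}. By Lemma \ref{lU}, $\psi=\Psi^{(j)}+O(\ep^{1/2})$ on $[\bar x_{j-1},\bar x_j]$. This interval has length at most $\Lambda$, and the distance from its endpoints to $x_j$ tends to infinity. By \eqref{Y}, the exponential decay of $s$ and the definition of $g$,
\begin{equation}\label{bulk}
\frac\ep2\int_{\bar x_{j-1}}^{\bar x_j}a_\ep Y\,dx=\pi\ep\rho^2g(b)+o(\ep).
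\end{equation}

Next we compute $H(\bar x_j)$. Put $w=\psi-P_j$. Note that $J\ee=-\ee$ and $J\bar\ee=\bar\ee$. Let $1\le j<L$. By Proposition \ref{prow}(ii) and Lemma \ref{lU}, on $\{|x-\bar x_j|\le1\}$ we have, in $C^1$,
\[
w=\begin{cases}
(-1)^{(j-1)/2}\kappa\big(e^{-\lambda(x-x_j)}-e^{-\lambda(x_{j+1}-x)}\big)\ee+O(\ep^{3/5}),&j\text{ odd},\\[1mm]
\kappa\big(e^{-\lambda(x-x_j)}+e^{-\lambda(x_{j+1}-x)}\big)\bar\ee+O(\ep^{3/5}),&j\text{ even}.
\end{cases}
\]
Here we used that the remainder in Proposition \ref{prow}(ii) is $O(e^{-2\lambda h_j/3})=O(\ep^{2/3})$ at the midpoint. The main terms are $O(\ep^{1/2})$.

For odd $j$ the main term of $w$ vanishes at $\bar x_j$, and for even $j$ that of $w_x$ does. By \eqref{taylor} and the invariance of $G_b$ under $\psi\mapsto\pm\bar\psi$, the Hessian of $G_b$ at $\pm e^{-iy}$ has the eigenfunction $\bar\ee$, with eigenvalue $\lambda^2$. So in both cases, at $x=\bar x_j$,
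\begin{align*}
G_b(\psi)-\tfrac12\|\psi_x\|^2&=(-1)^j\,2\lambda^2\kappa^2\|\ee\|^2e^{-\lambda h_j}+O(\ep^{11/10})\\
&=(-1)^j\pi\ep t_j+o(\ep).
\end{align*}
The last expression is also valid for $j=0$ and $j=L$, since then $w=O(\ep^{3/5})$ in $C^1$ and $t_j=0$.

At every $\bar x_j$ we also have $\la i\psi,\psi_y\ra=(-1)^{j+1}\pi+O(\ep^{1/2})$, $Y=O(\ep^{1/2})$ and $a_\ep-a=O(\ep\Lambda)$. As $\alpha=m\ep/2$, formula \eqref{Hpsi} becomes
\begin{equation}\label{ends}
H(\bar x_j)=(-1)^j\pi\ep\rho^2\Big(t_j-\frac m2\Big)+o(\ep),\qquad j=0,\dots,L .
\end{equation}
Inserting \eqref{bulk} and \eqref{ends} into \eqref{poh}, we obtain
\[
\mathcal F_j=(-1)^j\Big(t_j-\frac m2\Big)+\frac m2-jg(b)+o(1),
\]
which is the assertion. \qed

\end{document}
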